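# The four-sphere has no topological symplectic structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rigidity theorem of Eliashberg and Gromov leads to the notion of a topological symplectic manifold, whose transition maps are only required to be local uniform limits of symplectic maps. Hofer asked whether a sphere of dimension at least four can carry such a structure. We prove that the four-sphere cannot.

The key step is a rigidity theorem for families. A symplectic homeomorphism need not have a derivative. We show that in dimension four a family of them, parametrized by a sphere of dimension at least three, nevertheless has the local homotopy class of a family of unitary maps. The proof pulls the family back along a symplectic immersion of a thickened nilmanifold, in the spirit of Kirby's torus trick. It then compares different smooth approximations by means of holomorphic spheres in ruled surfaces.

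## 1. Introduction

### 1.1. The main theorem

A homeomorphism between open subsets of $(\mathbb R^{2n},\omega_0)$ is a **symplectic homeomorphism** if every point has a neighborhood on which it is a uniform limit of smooth symplectic embeddings. Such maps preserve orientation and volume, and they are closed under composition and inversion. A **topological symplectic structure** on a topological manifold is an atlas whose transition maps are symplectic homeomorphisms.

By the theorem of Eliashberg and Gromov [El, Gr2], a smooth symplectic homeomorphism is symplectic. It is then natural to ask whether topological symplectic manifolds inherit the topological restrictions of smooth ones. The basic test case is due to Hofer; see [HLS, BO] and the problem list in [MS].

**Question 1.1.** *Does $\mathbb S^{2n}$ admit a topological symplectic structure for some $n\ge 2$?*

We answer the question in dimension four.

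**Theorem 1.2.** *The four-sphere admits no topological symplectic structure.*

No compatibility between the atlas and a smooth structure is assumed. By Freedman's theorem [Fr], the statement therefore covers every homotopy four-sphere. It also shows that a shell cannot be turned inside out.

**Corollary 1.3.** *No symplectic homeomorphism between two open spherical shells in $\mathbb R^4$ exchanges the inner end with the outer end.*

Indeed, gluing two balls along such a map would produce a homotopy sphere with a topological symplectic structure.

#### 1.1.1. Background

Symplectic homeomorphisms of surfaces are the homeomorphisms preserving area and orientation. Their study was driven by the simplicity conjecture, proved by Cristofaro-Gardiner, Humilière and Seyfaddini [CHS]. That paper ends by asking about symplectic homeomorphisms in higher dimensions, where no such concrete description is available.

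Some symplectic features are known to survive uniform limits. Examples are coisotropic submanifolds with their characteristic foliations [HLS], and the Maslov class of a Lagrangian [MO]. Others do not survive: see the flexibility results of Buhovsky and Opshtein [BO], and the counterexample to the $C^0$ Arnold conjecture in [BHS].

The closest earlier work on existence is by Cristofaro-Gardiner and Zhang [CZ]. They show that a topological symplectic manifold has a bi-Lipschitz structure, and they deduce the first non-existence results. That obstruction vanishes on smoothable manifolds. To our knowledge, Theorem 1.2 gives the first obstruction for a smooth, orientable, even-dimensional manifold.

#### 1.1.2. The two classical obstructions

There are two standard proofs that $\mathbb S^4$ is not symplectic. Neither applies directly to homeomorphisms.

The first uses Stokes' theorem. If we replace the transition maps by smooth approximations, the cocycle condition fails by $C^0$-small symplectic maps. These contribute integrals of action functions to Stokes' formula. Such integrals behave like the Calabi invariant, which is not $C^0$-continuous.

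The second uses the fact that $\mathbb S^4$ has no almost complex structure. Here the difficulty is that the derivatives of the approximations need not converge. We will show that enough of their homotopy type survives for this second obstruction to apply.

### 1.2. Idea of the proof

#### 1.2.1. A substitute for the derivative

Let $\mathbb B\subset\mathbb R^4$ be the closed unit ball. Let $\mathcal E$ be the space of injective continuous maps $\mathbb B\to\mathbb R^4$ which are uniform limits of smooth symplectic embeddings, with the uniform topology. Let $G$ be the monoid of degree one maps $\mathbb S^3\to \mathbb S^3$. It contains $U(2)\subset SO(4)$. Define
$$
\delta:\mathcal E\to G,\qquad \delta(\tau)(v)=\frac{\tau(v)-\tau(0)}{|\tau(v)-\tau(0)|}.
$$

**Theorem 1.4.** *Let $k\geq 3$. For every continuous map $\tau:\mathbb S^k\to\mathcal E$, the class of $\delta\circ\tau$ lies in the image of $\pi_k(U(2))\to\pi_k(G)$.*

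For a family of smooth embeddings this is immediate, by taking the derivative at the origin. The difficulty is that each member of our family is approximable only on its own. We do not know that two nearby approximations can be joined by a small symplectic isotopy. So we cannot assemble the approximations into a smooth family.

#### 1.2.2. Immersed shells

We compare nearby approximations on a hypersurface. Let $Y$ be the Heisenberg nilmanifold, a circle bundle over the torus. A thin shell in the symplectization of $Y$ admits a symplectic immersion into $\mathbb B$. As in Kirby's torus trick [Ki], every approximation of $\tau_x$ lifts to an embedding into this shell.

Two approximations give two disjoint standard copies of $Y$. Collapsing their circles turns the region between them into a closed ruled surface, whose holomorphic spheres interpolate between the two copies. This produces a family of embeddings of a collar of $Y$, over all of $\mathbb S^k$, with the following property: the tangent planes of certain annuli are sent to symplectic planes. That property supplies the family of unitary maps.

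It remains to compare the new family with $\tau$. Here we use that $Y$ is aspherical, which prevents its embeddings from twisting. This step would fail for the round sphere, which can be rotated. That is why we need an immersion.

The use of holomorphic foliations to control families of symplectic maps goes back to Gromov [Gr1] and McDuff [Mc]. Hind, Pinsonnault and Wu [HPW] used compactified symplectizations to study symplectomorphism groups.

#### 1.2.3. Proof of Theorem 1.2

In Section 3 we prove the following elementary statement.

**Proposition 1.5.** *If $\mathbb S^4$ has a topological symplectic structure, then there is a continuous map $\tau:\mathbb S^3\to\mathcal E$ such that $\delta\circ\tau$ is homotopic to the clutching map $\mathbb S^3\to SO(4)\subset G$ of $T\mathbb S^4$.*

Assume this and Theorem 1.4. Then the clutching class of $T\mathbb S^4$ in $\pi_3(G)$ is the image of some $m\in\pi_3(U(2))=\mathbb Z$.

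Evaluation at a point gives a homomorphism $\pi_3(G)\to\pi_3(\mathbb S^3)=\mathbb Z$, the Euler number. It sends a generator of $\pi_3(U(2))$ to $\pm1$. Since $\chi(\mathbb S^4)=2$, we get $m=\pm2$.

Stabilization gives a second homomorphism $\pi_3(G)\to\pi_3^{s}=\mathbb Z/24$, which on linear maps is the $J$-homomorphism. It sends a generator of $\pi_3(U(2))$ to a generator, the Hopf class. It sends the clutching class to zero, because $T\mathbb S^4$ is stably trivial. Hence $24$ divides $m$, a contradiction. $\square$

#### Organization of the paper

Section 2 fixes notation and states the results that we quote. Section 3 proves Proposition 1.5. Section 4 contains the holomorphic curve argument. Section 5 proves Theorem 1.4, and Section 6 lists open questions.

## 2. Preliminaries

### 2.1. Local classes

Let $P$ be a compact space and let $O\subset P\times\mathbb R^4$ be open. A **family of local homeomorphisms** is a continuous map $g:O\to\mathbb R^4$ such that $(x,u)\mapsto(x,g_x(u))$ is locally injective and each $g_x$ preserves orientation.

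Let $c:P\to\mathbb R^4$ be continuous, with $(x,c_x)\in O$ for all $x$. For small $r>0$, the formula
$$
v\longmapsto \frac{g_x(c_x+rv)-g_x(c_x)}{|g_x(c_x+rv)-g_x(c_x)|}
$$
defines a map $P\to G$. Its homotopy class is independent of $r$. We call it the **local class** and write $[g,c]$. Since $G$ is a connected monoid, for $P=\mathbb S^k$ this is an element of $\pi_k(G)$, and composition in $G$ induces addition.

Radial and linear homotopies give the following properties.

- **(L1)** The class $[g,c]$ depends only on the homotopy class of the section $c$ of $O$. It vanishes if $g$ is independent of $x$ and has contractible domain.
- **(L2)** We have $[g\circ g',c]=[g,g'(c)]+[g',c]$.
- **(L3)** If $g$ is a smooth family of local diffeomorphisms, then $[g,c]$ is the class of $x\mapsto dg_x(c_x)\in GL^+(4,\mathbb R)\simeq SO(4)$.

For $\tau:\mathbb S^k\to\mathcal E$ we have $[\tau,0]=[\delta\circ\tau]$.

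### 2.2. The model shell

Let $\sigma$ be an area form of total area one on $\mathbb T^2$. Let $\varpi:Y\to\mathbb T^2$ be the principal $\mathbb R/\mathbb Z$-bundle with a connection form $\alpha$ satisfying $d\alpha=\varpi^*\sigma$. The universal cover $\widetilde Y$ is diffeomorphic to $\mathbb R^3$, and $\varpi$ induces an isomorphism on $H_1$.

Equip $Y\times(0,\infty)$, with second coordinate $s$, with the symplectic form
$$
\Omega=d(s\alpha)=ds\wedge\alpha+s\,\varpi^*\sigma .
$$
The **vertical annuli** are the products of a fiber of $\varpi$ with an interval. They are symplectic. Their tangent bundle is trivial, and so is its $\Omega$-orthogonal complement, which is $\varpi^*T\mathbb T^2$. Thus the tangent bundle of $Y\times(0,\infty)$ is symplectically trivial.

We use the following case of Gromov's local $h$-principle for symplectic immersions.

**Theorem 2.1** ([Gr2, §3.4.2], [EM, Chapter 16]). *Let $V^{2n}$ be an exact symplectic manifold whose tangent bundle is symplectically trivial. Let $A\subset V$ be a compact submanifold of positive codimension. Then some neighborhood of $A$ admits a symplectic immersion into $\mathbb R^{2n}$.*

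Apply this to $A=Y\times\{1\}$, and rescale both $\mathbb R^4$ and the coordinate $s$. We obtain numbers $0<a<b$ and a symplectic immersion
$$
\iota:\big(Y\times[a,b],\Omega\big)\longrightarrow \operatorname{int}\mathbb B .
$$
We fix it once and for all, and put $N=Y\times(a,b)$.

### 2.3. Ruled surfaces

We need two standard theorems on closed connected symplectic four-manifolds.

**Theorem 2.2** (Liu [Li], Ohta–Ono [OO]). *If $c_1(X)\cdot[\omega]>0$, then $(X,\omega)$ is a blow-up of a rational or ruled symplectic manifold.*

**Theorem 2.3** (McDuff [Mc]; see also [We]). *Let $(X,\omega)$ be a minimal ruled symplectic manifold over a surface of positive genus, with fiber class $F$. For every compatible almost complex structure $J$, the $J$-holomorphic spheres in the class $F$ are embedded and are the fibers of a smooth fibration of $X$. This fibration depends smoothly on $(\omega,J)$.*

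No genericity is needed in Theorem 2.3. The class $F$ generates the spherical classes, which excludes bubbling, and the spheres are automatically regular.

We also use two facts about surfaces. The identity component of $\operatorname{Diff}(\mathbb T^2)$ is homotopy equivalent to $\mathbb T^2$ [EE]. The diffeomorphisms of an annulus which are the identity near its boundary form a group homotopy equivalent to $\mathbb Z$, generated by the Dehn twist; this follows from [Sm].

## 3. Families of charts

In this section we prove Proposition 1.5. Suppose that $M=\mathbb S^4$ has a topological symplectic structure, and orient $M$ by its atlas. Choose finitely many charts $\varphi_c:V_c\to\mathbb R^4$ and compact sets $K_c\subset V_c$ whose interiors cover $M$.

Let $D$ be a closed hemisphere, identified with a Euclidean ball. We construct a continuous family of charts centered at the points of $D$, by transporting one chart along the radii.

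Choose a large integer $m$ and a fine partition of unity $\rho_1,\dots,\rho_l$ on $D$. We require that, for each $i$ and each $0\le n<m$, the set
$$
\{tp:\ p\in\operatorname{supp}\rho_i,\ n/m\le t\le (n+1)/m\}
$$
lies in some $K_c$. Define functions $0=s_0\le s_1\le\dots\le s_{ml}=1$ on $D$ by
$$
s_{nl+i}=\frac{n+\rho_1+\dots+\rho_i}{m}.
$$

Let $\nu=nl+i$, and let $c$ be the corresponding chart. For $p\in\operatorname{supp}\rho_i$, let $T_{\nu,p}$ be the translation, in the chart $\varphi_c$, which takes $s_{\nu-1}(p)\,p$ to $s_\nu(p)\,p$. For $\rho_i(p)=0$, let $T_{\nu,p}$ be the identity. The two definitions agree where both apply. Thus $T_{\nu,p}$ is continuous in $p$, and it is defined on a neighborhood of $s_{\nu-1}(p)\,p$ of uniform size.

Let $g_0$ be the inverse of a chart, translated so that $g_0(0)$ is the center of $D$. Set
$$
g_p=T_{ml,p}\circ\dots\circ T_{1,p}\circ g_0 .
$$
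On a sufficiently small ball, independent of $p$, this is a continuous family of embeddings with $g_p(0)=p$.

Carry out this construction on both hemispheres, obtaining $g^+$ and $g^-$. For $x$ on the equator $\mathbb S^3$, put
$$
\tau_x=(g^-_x)^{-1}\circ g^+_x .
$$
This is a composition of a bounded number of translations and transition maps. Each transition map is evaluated near a point which ranges over a fixed compact subset of its domain.

By the Lebesgue number lemma and uniform continuity, there is a ball around $0$, independent of $x$, on which every step takes place inside an open set where that step is a uniform limit of symplectic embeddings. Hence each $\tau_x$ is such a limit on this ball. After conjugating by a dilation, we get a continuous map $\tau:\mathbb S^3\to\mathcal E$.

Finally, let $E^\pm_p$ be the exponential charts of the round metric, given by positive orthonormal frames over the two hemispheres. The families $(E^\pm_p)^{-1}g^\pm_p$ are defined over discs, so their local classes on the equator vanish. By (L2) and (L3), $[\tau,0]$ is the class of the derivative of $(E^-_x)^{-1}E^+_x$. This is the clutching map of $T\mathbb S^4$. $\square$

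## 4. Rulings between standard hypersurfaces

### 4.1. Blocks and their compactifications

Fix $0<t_-<t_+$. A **block** is a compact symplectic four-manifold $R$ with two boundary components, subject to the following conditions.

1. Neighborhoods of the boundary components are identified symplectically with $Y\times[t_-,t_-+\epsilon)$ and $Y\times(t_+-\epsilon,t_+]$.
2. The inclusion of each boundary component induces an isomorphism on homology.

Collapsing the boundary circles gives a closed symplectic manifold $X$, the symplectic cut of $R$ [Le]. The two boundary components become disjoint symplectic tori $T_-$ and $T_+$. They have areas $t_-$ and $t_+$, and self-intersections $-1$ and $+1$.

A neighborhood of $T_\pm$ is a disc bundle in a Hermitian line bundle with connection. Its fibers are the closed-up vertical annuli, and $s=t_\pm\mp\pi|z|^2$, where $|z|$ is the fiber norm. In the splitting $H\oplus V$ into horizontal and vertical planes, the symplectic form is $s\sigma\oplus\omega_V$, with $\omega_V$ the standard area form of the fiber.

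Let $J_0$ be the almost complex structure on this neighborhood which preserves the splitting. On $V$ it is the complex structure of the fiber, and on $H$ it is a fixed complex structure of $\mathbb T^2$. It is compatible with the symplectic form, and $T_\pm$ is $J_0$-holomorphic.

**Lemma 4.1.** *The manifold $X$ is a minimal ruled surface over a torus, and its fiber class satisfies $F\cdot T_\pm=1$.*

*Proof.* By the second condition on a block, $\chi(X)=0$ and both inclusions $T_\pm\to X$ induce isomorphisms on $H_1$. Hence $b_1(X)=b_2(X)=2$, and $T_+,T_-$ form an orthogonal basis of $H_2(X;\mathbb Q)$.

The adjunction formula gives $c_1\cdot T_\pm=\pm1$. Thus $c_1$ is Poincaré dual to $T_++T_-$ over $\mathbb Q$, and
$$
c_1\cdot[\omega]=t_++t_->0 .
$$
By Theorem 2.2 and the values of $b_1$ and $\chi$, the manifold $X$ is ruled over a torus and has not been blown up.

The projection of $T_\pm$ to the base is an isomorphism on $H_1$, so it has degree $1$ or $-1$. Choose a compatible almost complex structure equal to $J_0$ near $T_\pm$. By Theorem 2.3 and positivity of intersections, $F\cdot T_\pm\geq 0$. The lemma follows. $\square$

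### 4.2. Extending rulings

A **ruling** of a block $R$ consists of:

- a smooth foliation by compact symplectic annuli, each joining the two boundary components, which agrees near $\partial R$ with the foliation by vertical annuli;
- a smooth function $\rho:R\to[t_-,t_+]$, equal to $s$ near $\partial R$, whose restriction to each leaf has no critical points.

The levels of $\rho$ are hypersurfaces, and the leaves cut them into circles.

If two ruled blocks are glued along a common boundary component, their rulings fit together to give a ruling of the union. We call it their **concatenation**.

A **family of blocks** over a manifold $U$ is a smooth fiber bundle over $U$ whose fibers are blocks. The symplectic forms and the boundary identifications are required to vary smoothly.

**Proposition 4.2.** *Let $A\subset A'$ be compact subsets of $U$. Suppose that we are given a smooth family of rulings over a neighborhood of $A$. Then there is a smooth family of rulings over a neighborhood of $A'$ which agrees with the given one near $A$.*

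*Proof.* Pass to the family of symplectic cuts $X_x$. Throughout, we shrink the neighborhoods of $A$ and $A'$ as needed.

*Step 1: holomorphic spheres.* For $x$ near $A$, the given leaves close up to a foliation of $X_x$ by symplectic spheres. Near $T_\pm$ these spheres are the fibers of the disc bundles.

The compatible complex structures preserving a given symplectic plane form a contractible space. So we can choose a smooth family of compatible almost complex structures $J_x$ with two properties: $J_x=J_0$ near $T_\pm$, and for $x$ near $A$ the given spheres are $J_x$-holomorphic.

By Lemma 4.1 and Theorem 2.3, the $J_x$-holomorphic spheres in the class $F$ foliate $X_x$, smoothly in $x$. Each of them meets each of $T_+$ and $T_-$ exactly once, transversely. For $x$ near $A$, the given spheres are holomorphic and meet $T_+$ once. They therefore lie in the class $F$, and the two foliations coincide.

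*Step 2: making the leaves vertical near $T_\pm$.* Let $T=T_+$. Let $p:X_x\to T$ send each point to the intersection of its leaf with $T$. At a point $w\in T$, in the splitting $H\oplus V$, we have
$$
dp(h,v)=h+\Lambda_w v .
$$
The map $\Lambda_w:V\to H$ is complex linear, because the kernel of $dp$ is a complex line.

Fix a smooth nondecreasing function $\chi:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. On the disc bundle of radius $\epsilon$ define
$$
\kappa_\epsilon(z)=\chi(|z|/\epsilon)\,z,
$$
and extend $\kappa_\epsilon$ by the identity. Put $p_\epsilon=p\circ\kappa_\epsilon$. Near $T$, this is the projection of the disc bundle.

The map $\kappa_\epsilon$ preserves the connection, so $d\kappa_\epsilon=\mathrm{id}_H\oplus K$. Here $K$ is bounded independently of $\epsilon$, and $\det K\ge0$. At a point of the disc bundle over $w$ we therefore have
$$
dp_\epsilon(h,v)=h+\Lambda_wKv+O(\epsilon)\,|(h,v)|,
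$$
uniformly for $x$ in a compact set.

Omitting the error term, the kernel is the graph $\{(-\Lambda_wKv,v)\}$. Since $\Lambda_w$ is complex linear, $\Lambda_w^*\sigma=c\,\omega_V$ for some $c\ge0$. The symplectic form restricts to this graph as
$$
(1+s\,c\det K)\,\omega_V\ \ge\ \omega_V .
$$
Thus, for small $\epsilon$, the map $p_\epsilon$ is a submersion with symplectic fibers.

The same estimate holds along the linear homotopy from $\chi$ to $1$. By Ehresmann's theorem, the fibers of $p_\epsilon$ are still spheres. Each meets $T_+$ and $T_-$ once.

If $p$ is already the bundle projection on the disc bundle of radius $\epsilon$, then $p_\epsilon=p$. So for small $\epsilon$ nothing changes near $A$.

Now perform the same modification near $T_-$. Undoing the cut, we obtain the required foliations by annuli.

*Step 3: the function.* On an annulus, consider the functions without critical points which agree with a standard height function near the boundary. The diffeomorphisms which are the identity near the boundary act transitively on these functions. The stabilizer of the standard function is homotopy equivalent to $\mathbb Z$ and is generated by the Dehn twist. By the fact recalled in Section 2.3, the space of such functions is contractible.

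Our leaves form a bundle of annuli. We can therefore extend $\rho$ from a neighborhood of $A$ to a neighborhood of $A'$. $\square$

## 5. Proof of the rigidity theorem for families

We now prove Theorem 1.4. Fix $k\ge3$ and a continuous map $\tau:\mathbb S^k\to\mathcal E$.

### 5.1. Lifting the approximations

For $x\in\mathbb S^k$, set
$$
\Phi_x=\tau_x\circ\iota:N\to\mathbb R^4 .
$$
By invariance of domain, $(x,u)\mapsto(x,\Phi_x(u))$ is a local homeomorphism $\mathbb S^k\times N\to\mathbb S^k\times\mathbb R^4$. Pulling back by it gives $\mathbb S^k\times N$ a new smooth structure, with a smooth fiberwise symplectic form.

We write $\mathcal N$ for this smooth manifold and $N_x$ for its fiber over $x$. As a topological space, $N_x$ is $N$. By construction, $\Phi_x:N_x\to\mathbb R^4$ is a smooth family of symplectic immersions.

Choose numbers
$$
a<a'<t_0<t_1<\dots<t_k<b'<b,
$$
and $\eta>0$ such that the intervals $[t_i-2\eta,t_i+2\eta]$ are disjoint and lie in $(a',b')$. Give $N$ a product metric $d$.

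**Lemma 5.1.** *There is an open cover $U_0,\dots,U_k$ of $\mathbb S^k$ with the following property. For each $i$ there is a smooth family of symplectic embeddings*
$$
e_{i,x}:\big(Y\times(t_i-\eta,t_i+\eta),\Omega\big)\longrightarrow N_x,\qquad x\in U_i .
$$
*Each $e_{i,x}$ is homotopic to the inclusion and moves points by less than $\eta/4$.*

*Proof.* Choose $r<\eta/4$ so small that the balls of radius $3r$ centered in $Y\times[a',b']$ are convex subsets of $N$ on which $\iota$ is injective. Every $\Phi_x$ is then injective on these balls.

By compactness, there is $\epsilon>0$ such that $\Phi_x(B(u,r))$ contains the $\epsilon$-ball around $\Phi_x(u)$, for all $x$ and all $u\in Y\times[a',b']$.

Let $f:\mathbb B\to\mathbb R^4$ be a smooth symplectic embedding which is $\epsilon$-close to $\tau_x$. There is a unique map $e:Y\times[a',b']\to N$ with
$$
d(e(u),u)<r,\qquad \Phi_x\circ e=f\circ\iota .
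$$
It is continuous and homotopic to the inclusion. The second equation shows that it is smooth and symplectic as a map to $N_x$. For fixed $f$, it depends smoothly on $x$.

The map $e$ is also injective. Indeed, suppose that $e(u)=e(u')$. Then $d(u,u')<2r$, and $\iota(u)=\iota(u')$ because $f$ is injective. Hence $u=u'$.

Now take a fine triangulation of $\mathbb S^k$. Let $U_i$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the $i$-simplices. For fixed $i$ these stars are disjoint. If the triangulation is fine enough, each star has a single smooth symplectic embedding $f$ which is $\epsilon$-close to $\tau_x$ for all $x$ in the star. Let $e_{i,x}$ be the restriction of its lift. $\square$

Put $Y_{i,x}=e_{i,x}(Y\times\{t_i\})$. This hypersurface separates the two ends of $N$. The part of its collar with $s>t_i$ lies on its upper side.

If $i<j$ and $x\in U_i\cap U_j$, then $Y_{i,x}$ lies below $Y_{j,x}$. Let $R_{ij,x}$ be the compact region between them.

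Both hypersurfaces are included in $N$ by homotopy equivalences. The Mayer–Vietoris sequence, applied first to $Y_{i,x}$ and then to $Y_{j,x}$, shows that both are included in $R_{ij,x}$ by homology isomorphisms. So the regions $R_{ij,x}$ form a family of blocks over $U_i\cap U_j$.

### 5.2. A family of hypersurfaces

Choose compact sets $A_i\subset U_i$ whose interiors cover $\mathbb S^k$.

**Lemma 5.2.** *For all $i<j$ there are smooth families of rulings $\mathcal R_{ij}$ of $R_{ij,x}$, defined for $x$ near $A_i\cap A_j$, with the following property. Whenever $i<l<j$, the ruling $\mathcal R_{ij}$ is the concatenation of $\mathcal R_{il}$ and $\mathcal R_{lj}$ for $x$ near $A_i\cap A_l\cap A_j$.*

*Proof.* We use induction on $j-i$. The condition prescribes $\mathcal R_{ij}$ near $A_i\cap A_l\cap A_j$ for each intermediate index $l$.

Consider two intermediate indices $l<m$. Near $A_i\cap A_l\cap A_m\cap A_j$, both prescriptions equal the concatenation of $\mathcal R_{il}$, $\mathcal R_{lm}$ and $\mathcal R_{mj}$, by the inductive hypothesis. So the prescriptions define a family of rulings near
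$$
A_i\cap A_j\cap\bigcup_{i<l<j}A_l .
$$
Proposition 4.2 extends it to a neighborhood of $A_i\cap A_j$. $\square$

Let $\chi_0,\dots,\chi_k$ be a smooth partition of unity with $\chi_i$ supported in the interior of $A_i$, and set $t(x)=\sum_i\chi_i(x)t_i$. For $x\in \mathbb S^k$, let $i$ and $j$ be the smallest and largest indices with $x\in A_i$ and $x\in A_j$. Define
$$
Y_x=\{\rho=t(x)\}\subset R_{ij,x},
$$
where $\rho$ is the function of the ruling $\mathcal R_{ij}$. If $i=j$, put $Y_x=Y_{i,x}$.

Let $\Pi_x$ be the field of tangent planes to the leaves along $Y_x$. If $i=j$, we use the vertical annuli of the collar. These planes are symplectic and transverse to $Y_x$.

Near a given $x_0$, the indices that occur for $x$ are among those that occur for $x_0$. By Lemma 5.2, all the rulings involved are restrictions of one family of rulings. Hence $Y_x$ and $\Pi_x$ depend smoothly on $x$.

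Each $Y_x$ lies in $Y\times(a',b')$ and separates the two ends of $N$.

**Lemma 5.3.** *There are $\epsilon>0$ and a smooth family of orientation-preserving embeddings*
$$
j_x:Y\times(-2\epsilon,2\epsilon)\longrightarrow N_x,\qquad x\in\mathbb S^k,
$$
*with the following properties.*

1. *We have $j_x(Y\times\{0\})=Y_x$, and the positive half of the collar is mapped to the upper side of $Y_x$.*
2. *The map $j_x|_{Y\times\{0\}}$ is homotopic to the inclusion of a level of $N$.*
3. *Along $Y\times\{0\}$, the derivative of $j_x$ maps the tangent planes of the vertical annuli to $\Pi_x$, preserving their orientations.*

*Proof.* The leaves cut $Y_x$ into circles. We orient them so that the direction of increasing $\rho$, followed by the direction of the circle, is positive in $\Pi_x$. The union of the $Y_x$ is then an oriented circle bundle over a torus bundle over $\mathbb S^k$.

The torus bundle is trivial, because $\pi_{k-1}(\operatorname{Diff}(\mathbb T^2))=0$ for $k\ge3$. Moreover,
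$$
H^2(\mathbb S^k\times\mathbb T^2;\mathbb Z)=H^2(\mathbb T^2;\mathbb Z),
$$
so the circle bundle is pulled back from its restriction over a single point $x_0$.

Sliding along the leaves identifies $Y_{x_0}$ with some $Y_{i,x_0}$, and hence with $Y$, as an oriented circle bundle. We obtain a smooth family of diffeomorphisms $Y\to Y_x$ which preserve the oriented circles. They satisfy (2) at $x_0$, and therefore at every $x$.

Extend them to collars by flowing along a fiberwise vector field which, on $Y_x$, lies in $\Pi_x$ and points towards increasing $\rho$. $\square$

### 5.3. The hypersurfaces do not twist

We now forget the smooth structure of $\mathcal N$ and regard the $j_x$ as topological embeddings in $N$. Identify $\widetilde Y$ with $\mathbb R^3$, so that
$$
\widetilde N=\mathbb R^3\times(a,b)\subset\mathbb R^4,
$$
compatibly with the orientations. Since $\mathbb S^k$ is simply connected, $j$ lifts to a family $\tilde j_x$ between the universal covers. Put $u_0=(0,0)\in\mathbb R^3\times\mathbb R$.

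**Lemma 5.4.** *The local class $[\tilde j,u_0]\in\pi_k(G)$ vanishes.*

*Proof.* We construct a local inverse of $\tilde j_x$ which extends to a map with a single zero and with standard behavior far away. Let
$$
C=\{(x,j_x(y,s)):\ |s|\le\epsilon\}\subset\mathbb S^k\times N .
$$

There are two maps $C\to Y$: the restriction of the projection $\mathrm{pr}:\mathbb S^k\times N\to Y$, and the map $(x,j_x(y,s))\mapsto y$. By Lemma 5.3(2), they induce the same map on fundamental groups. They are homotopic because $Y$ is aspherical.

The subset $C$ has an outer collar, so the homotopy extends. We obtain a continuous map $q:\mathbb S^k\times N\to Y$, homotopic to $\mathrm{pr}$, with
$$
q_x(j_x(y,s))=y\qquad\text{for }|s|\le\epsilon .
$$
Lift this homotopy to the universal covers, starting at the projection $\widetilde N\to\mathbb R^3$. Call its endpoint $\tilde q$.

Changing $\tilde j$ by a deck transformation does not affect its local class, by (L1) and (L2). So we may assume that $\tilde q_x(\tilde j_x(y,s))=y$ for $|s|\le\epsilon$.

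Define $h_x:N\to\mathbb R$ by $h_x(j_x(y,s))=s$ for $|s|\le\epsilon$. Extend it by $\epsilon$ above this collar and by $-\epsilon$ below it. We use the same letter for its lift to $\widetilde N$. Put
$$
\Psi_x=(\tilde q_x,h_x):\widetilde N\to\mathbb R^4,\qquad c_x=\tilde j_x(u_0).
$$

The function $h_x$ vanishes exactly on the preimage of $Y_x$. This preimage is $\tilde j_x(\mathbb R^3\times\{0\})$, because $j_x$ induces an isomorphism on fundamental groups. Thus $c_x$ is the only zero of $\Psi_x$.

Also, $\Psi_x\circ\tilde j_x$ is the identity near $u_0$. By (L2), it suffices to show that $[\Psi,c]=0$.

Let $Q=D\times[a',b']$, where $D\subset\mathbb R^3$ is a large ball centered at $0$. We take $D$ so large that every $c_x$ lies in the interior of $Q$. Since $Q$ is convex and $c_x$ is the only zero of $\Psi_x$, the class $[\Psi,c]$ is represented by the family
$$
\Psi_x/|\Psi_x|:\partial Q\longrightarrow\mathbb S^3 .
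$$

By compactness of $\mathbb S^k\times Y\times[a',b']$, the lifted homotopy between $\tilde q$ and the projection moves points a bounded distance, for a metric lifted from $Y$. After enlarging $D$, this homotopy never takes the value $0$ on $\partial D\times[a',b']$.

Deform the first component of $\Psi_x$ by this homotopy. At the same time, deform $h_x$ linearly to $s-t_0$. The second component stays positive on $D\times\{b'\}$ and negative on $D\times\{a'\}$. Hence no zero appears on $\partial Q$.

The resulting map $(y,s)\mapsto(y,s-t_0)$ is independent of $x$. So $[\Psi,c]=0$. $\square$

### 5.4. Conclusion

Let $\tilde\iota:\widetilde N\to\operatorname{int}\mathbb B$ be the composition of the covering map with $\iota$. Consider the family
$$
\Theta_x=\tau_x\circ\tilde\iota\circ\tilde j_x .
$$
We compute its local class at $u_0$ in two ways.

First, (L2) expresses this class as a sum of three terms. The term of $\tilde j$ vanishes by Lemma 5.4. The term of $\tilde\iota$ vanishes by (L1), since $\widetilde N$ is contractible. The term of $\tau$ equals $[\tau,0]$ by (L1), since the ball is contractible. Thus
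$$
[\Theta,u_0]=[\delta\circ\tau].
$$

Second, $\Theta_x$ is the composition of the covering map of $Y\times(-2\epsilon,2\epsilon)$ with $\Phi_x\circ j_x$. It is therefore a *smooth* family of orientation-preserving local diffeomorphisms. By (L3), its local class is that of the matrices $D_x=d\Theta_x(u_0)$.

Let $v_1,v_2$ be a positive basis of the tangent plane to the lifted vertical annulus at $u_0$. Lemma 5.3(3), together with the fact that $\Phi_x$ is symplectic on $N_x$, gives
$$
\omega_0(D_xv_1,D_xv_2)>0 .
$$
Let $e_1,\dots,e_4$ be the standard basis of $\mathbb R^4=\mathbb C^2$, with $e_2=ie_1$. After multiplying on the right by a constant matrix of positive determinant, we may assume that every $D_x$ lies in
$$
\mathcal P=\{D\in GL^+(4,\mathbb R):\ \omega_0(De_1,De_2)>0\}.
$$

The inclusion $U(2)\subset\mathcal P$ is a homotopy equivalence. To see this, note that $\mathcal P$ fibers over the space of pairs $(w_1,w_2)$ with $\omega_0(w_1,w_2)>0$. This base retracts onto the pairs $(w,iw)$ with $|w|=1$, and the fiber retracts onto a circle. These retractions identify the fibration with $U(1)\to U(2)\to\mathbb S^3$.

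Hence $[\delta\circ\tau]$ lies in the image of $\pi_k(U(2))$. This proves Theorem 1.4, and with it Theorem 1.2. $\square$

## 6. Discussion and open questions

### 6.1. Other four-manifolds

We used the topology of $\mathbb S^4$ in Section 3, to construct families of charts over two discs. On a general four-manifold, such families need not exist even over the two-skeleton. One would have to make Theorem 1.4 compatible with composition, and this is not proved here.

**Question 6.1.** *Does every closed topological symplectic four-manifold satisfy $\chi+\operatorname{sign}\equiv0 \pmod 4$, as almost complex four-manifolds do?*

Our argument also leaves open whether the cohomological obstruction survives. It says nothing about $\mathbb S^1\times\mathbb S^3$, for example.

**Question 6.2.** *Does every closed topological symplectic four-manifold have a real cohomology class of degree two with positive square?*

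### 6.2. Groups of symplectic homeomorphisms

Theorem 1.4 distinguishes symplectic from volume-preserving homeomorphisms at the level of homotopy theory. Consider the rotations $v\mapsto xvx^{-1}$ of $\mathbb R^4=\mathbb H$, parametrized by the unit quaternions $x$. Their class in $\pi_3(G)$ has Euler number zero, and its stabilization is twice a generator of $\mathbb Z/24$. So it does not come from $U(2)$.

This family of volume-preserving maps therefore cannot be deformed, through homeomorphisms of $\mathbb R^4$, into the closure of the group of symplectic diffeomorphisms.

**Question 6.3.** *Is the inclusion $U(2)\to\mathcal E$ a weak homotopy equivalence?*

### 6.3. Higher dimensions

The immersion of Section 2.2 and the topological argument of Section 5.3 have analogues in every dimension. Proposition 4.2 does not: it relies on the classification of ruled surfaces and on positivity of intersections. Question 1.1 for $n\ge3$ is therefore not settled by our method, and neither are the higher-dimensional simplicity questions of [CHS].

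## References

[BHS] L. Buhovsky, V. Humilière and S. Seyfaddini, *A $C^0$ counterexample to the Arnold conjecture*, Invent. Math. 213 (2018).

[BO] L. Buhovsky and E. Opshtein, *Some quantitative results in $C^0$ symplectic geometry*, Invent. Math. 205 (2016).

[CHS] D. Cristofaro-Gardiner, V. Humilière and S. Seyfaddini, *Proof of the simplicity conjecture*, Ann. of Math. 199 (2024); arXiv:2001.01792.

[CZ] D. Cristofaro-Gardiner and B. Zhang, *Topological symplectic manifolds and bi-Lipschitz structures*, preprint, 2026.

[EE] C. J. Earle and J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).

[El] Y. Eliashberg, *A theorem on the structure of wave fronts and its application in symplectic topology*, Funct. Anal. Appl. 21 (1987).

[EM] Y. Eliashberg and N. Mishachev, *Introduction to the $h$-principle*, Graduate Studies in Mathematics 48, AMS, 2002.

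[Fr] M. H. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[Gr1] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[Gr2] M. Gromov, *Partial differential relations*, Springer, 1986.

[HLS] V. Humilière, R. Leclercq and S. Seyfaddini, *Coisotropic rigidity and $C^0$-symplectic geometry*, Duke Math. J. 164 (2015).

[HPW] R. Hind, M. Pinsonnault and W. Wu, *Symplectomorphism groups of non-compact manifolds, orbifold balls, and a space of Lagrangians*, J. Symplectic Geom. 14 (2016).

[Ki] R. C. Kirby, *Stable homeomorphisms and the annulus conjecture*, Ann. of Math. 89 (1969).

[Le] E. Lerman, *Symplectic cuts*, Math. Res. Lett. 2 (1995).

[Li] A.-K. Liu, *Some new applications of general wall crossing formula, Gompf's conjecture and its applications*, Math. Res. Lett. 3 (1996).

[Mc] D. McDuff, *The structure of rational and ruled symplectic 4-manifolds*, J. Amer. Math. Soc. 3 (1990).

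[MO] C. Membrez and E. Opshtein, *$C^0$-rigidity of Lagrangians and punctured holomorphic disks in the cotangent bundle*, Compos. Math. 157 (2021).

[MS] D. McDuff and D. Salamon, *Introduction to symplectic topology*, third edition, Oxford University Press, 2017.

[OO] H. Ohta and K. Ono, *Notes on symplectic 4-manifolds with $b_2^+=1$, II*, Internat. J. Math. 7 (1996).

[Sm] S. Smale, *Diffeomorphisms of the 2-sphere*, Proc. Amer. Math. Soc. 10 (1959).

[We] C. Wendl, *Holomorphic curves in low dimensions*, Lecture Notes in Mathematics 2216, Springer, 2018.
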